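# Finding Long Directed Paths Is Easy When Girth And Out-Degree Are Large

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thomassé conjectured that a digraph with girth $g$ and minimum out-degree $d$ contains a directed path of length $(g-1)d$. This statement would have implied the Caccetta–Häggkvist conjecture, but it is false for $g\ge 4$. Cheng and Keevash [arXiv:2402.16776] conjectured that it holds up to a constant factor. We prove their conjecture for all $g$ and $d$, and we give a deterministic polynomial-time algorithm that finds a path of length $\Omega(gd)$. To our knowledge, it was not previously known that any lower bound on the girth forces a path of length $3d$ for all $d$. The main ingredient is a coloring theorem for digraphs with no path of length $gk$, that is, for the No-instances of Longest Path Above Girth.

## 1 Introduction

**Longest Path Above Girth.** In this problem we receive a digraph of girth $g$ and an integer $k$, and we ask for a path of length at least $gk$. Throughout, paths and cycles are directed and simple. Jacob, Włodarczyk and Zehavi [8] proved that the problem is W[1]-hard and lies in XP. Their algorithm rests on a structural fact: if the directed treewidth is large in terms of $k$, then the desired path exists. It is natural to ask which other conditions force a path many times longer than the girth.

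The classic candidate is large minimum out-degree, and here directed treewidth is of no help. Take the complete $d$-ary out-tree of depth $d+g-2$, and add edges from every leaf to its $d$ ancestors closest to the root. This digraph has girth $g$ and all out-degrees equal to $d$, yet its directed treewidth is 1.

**Thomassé's Conjecture.** Thomassé conjectured that girth $g$ and minimum out-degree $d$ force a path of length $(g-1)d$ (see [12]). The case $g=3$ was recently settled [14, 15], following an asymptotic result of Ren, Xue and Yang [11]. For larger girth the conjecture fails, as shown by Bai and Manoussakis [1] for even $g\geq 4$ and by Cheng and Keevash [3] for all $g\ge4$. For even $g$, the examples in [3] have no path longer than $(gd+g-2)/2$.

Cheng and Keevash therefore conjectured a lower bound of $c\cdot gd$ for an absolute constant $c>0$. They proved the bound $2d(1-1/g)$ in general. Using the Local Lemma, they also proved $\Omega(gd/\log d)$ when all in-degrees are $O(d)$. They left the conjecture open even for regular digraphs, and asked whether the ratio of the longest path length to $d$ must tend to infinity with $g$. Our main result confirms the conjecture in full.

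> **Theorem 1.** There is a constant $c>0$ such that every digraph with minimum out-degree $d\ge1$ and girth $g$ contains a path of length at least $c\cdot gd$. Such a path can be found in deterministic polynomial time.

By the examples above, the bound is optimal apart from the value of $c$, which is at most $1/2$. We make no attempt to optimize $c$ and leave its best value open. Since a path cannot have more vertices than the digraph, Theorem 1 also strengthens, up to a constant factor, the bound $g=O(n/d)$ of Chvátal and Szemerédi [4].

We may repeatedly delete vertices of out-degree less than $k/c$ and apply Theorem 1 to whatever remains. This gives the following.

> **Corollary 2.** Given a digraph of girth $g$ and an integer $k\geq 1$, one can find in polynomial time either a path of length at least $gk$, or a vertex ordering in which every vertex has $O(k)$ later out-neighbors.

**Coloring Digraphs Without Long Paths.** Fix an integer $t\ge1$, and call a path *medium* if its length lies in $[t,3t]$. Given a vertex coloring, write $\alpha\Rightarrow\alpha'$ if some medium path starts at a vertex of color $\alpha$ and ends at a vertex of color $\alpha'$. The coloring is *$t$-oriented* if there are no colors $\alpha,\alpha'$, equal or distinct, with both $\alpha\Rightarrow\alpha'$ and $\alpha'\Rightarrow\alpha$. This is an oriented coloring, in the sense of [10], of the digraph whose edges represent medium paths.

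> **Theorem 3.** Let $G$ be a strongly connected digraph with at least two vertices and girth at least $50t$. In polynomial time one can find a path $P$ of length $|P|\ge t$ and a $t$-oriented coloring of $G$ with $2^{O(|P|/t)}$ colors.

In particular, for $t=\lfloor g/50\rfloor\geq 1$, a strongly connected digraph with no path of length $gk$ needs only $2^{O(k)}$ colors, whatever its size, degrees and girth.

### 1.1 Techniques

**From Colors to Paths.** Like Bollobás and Scott [2] in their work on heavy paths, we build the path backwards from its last vertex. We use depth-first search along reversed edges. The last vertex $w$ to be discovered has all its out-neighbors on the stack, so it suffices to keep these out-neighbors far apart on average.

We do not know $w$ in advance, and there may be too many vertices to protect them all individually. We protect the color classes instead, using multiplicative weights in the style of the "specialists" of Freund et al. [5]. With $M$ colors we lose only $O(\log M)$ of the $d$ out-neighbors. This is why Theorem 3 must be single-exponential.

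**Constructing the Coloring.** We remove the top $t$ levels of a depth-first search tree and recurse into the strong components of the remainder. If there is no path of length $gk$, the recursion has depth $O(k)$. The removed vertices are ranked by the lengths of certain paths, as in the Gallai–Roy theorem [6]. Every vertex then records the ranks that it sees nearby. Related records appear in colorings of exact distance graphs [7].

A rank may take $\log k$ bits, so this alone gives only $2^{O(k\log k)}$ colors. A large rank is witnessed by a long path, and we would like to charge the bits to that path. However, the witnesses from different levels may intersect. We therefore remove one witness from each component as well, and prove that every component at the next level can then be entered by a much longer path (Lemma 8). The removed witness needs ranks of its own, which may call for another witness. We follow up on it only if the new witness is at least twice as long, and this keeps the total charge linear.

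## 2 Preliminaries

**General Notation.** Logarithms are in base 2, and the constants in $O(\cdot)$ are absolute. Digraphs are finite and have no loops or parallel edges. The length $|W|$ of a walk $W$ is its number of edges. We write $P[u,v]$ for the subpath of $P$ from $u$ to $v$, and $\mathrm{dist}_H(u,v)$ for the distance from $u$ to $v$ in $H$. A path *enters* a set $Z$ if its last vertex lies in $Z$ and no other vertex does.

**Short Walks.** Until the final proof of Theorem 1, $G$ and $t$ are as in Theorem 3. We use the following consequence of the girth bound throughout.

> **Observation 4.** Every walk in $G$ of length less than $50t$ is a path.

## 3 Rankings and Layers

We first describe what a vertex has to record about a removed set.

**Rankings.** A *ranking* of a subgraph $H$ of $G$ consists of a set $Z\subseteq V(H)$ and a function $\sigma\colon Z\to\{1,2,\dots\}$ with the following property. For every path in $H$ of length at most $9t$ from $y\in Z$ to $z\in Z$, we have $\sigma(y)\le\sigma(z)$, and the inequality is strict if the path has length at least $t$.

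The *signature* of $v\in V(H)$ is the triple of numbers

$$
\begin{aligned}
b(v)&=\max\{\sigma(z): z\in Z,\ \mathrm{dist}_H(z,v)\le 3t\},\\
b^*(v)&=\max\{\sigma(z): z\in Z,\ \mathrm{dist}_H(z,v)\le 6t\},\\
a(v)&=\min\big(\{b^*(v)+1\}\cup\{\sigma(z): z\in Z,\ \mathrm{dist}_H(v,z)\le 3t\}\big),
\end{aligned}
$$

where $\max\emptyset=0$. All three entries are at most $b^*(v)+1$.

> **Lemma 5.** Let $(Z,\sigma)$ be a ranking of $H$. Consider two medium paths in $H$, one from $w$ to $u$ and one from $u'$ to $w'$. If $w,w'$ have equal signatures and $u,u'$ have equal signatures, then neither path meets $Z$.

*Proof.* By symmetry, suppose that the first path contains $z\in Z$. Then $b(u')=b(u)\ge\sigma(z)$. So there is $y\in Z$ with $\sigma(y)\ge\sigma(z)$ and $\mathrm{dist}_H(y,u')\le3t$. The second path now gives $b^*(w')\ge\sigma(z)$. Hence
$$a(w')=a(w)\le\sigma(z)\le b^*(w'),$$
and there is $z'\in Z$ with $\sigma(z')\le\sigma(z)$ and $\mathrm{dist}_H(w',z')\le 3t$.

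Walk from $y$ to $u'$, along the second path, and on to $z'$. This walk has length in $[t,9t]$, so it is a path, and therefore $\sigma(y)<\sigma(z')$. This contradicts $\sigma(z')\le\sigma(z)\le\sigma(y)$. ∎

**Layers.** For the rest of this section, let $K$ be a vertex set with $G[K]$ strongly connected. A linearly ordered set $B\subseteq K$ is *$r$-ordered* if $y<z$ whenever $G[K]$ has a path of length in $[1,r]$ from $y\in B$ to $z\in B$.

A *layer of $K$ of height $\beta$* is an $18t$-ordered set $B\subseteq K$, together with an *access path* $A_y$ in $G$ for each $y\in B$, such that

1. $A_y$ ends at $y$ and has length at least $\beta$, and
2. $V(A_y)\cap K\subseteq\{y'\in B: y'\le y\}$.

A *$B$-chain* is a walk in $G[K]$ that starts and ends in $B$ and takes at most $9t$ steps between consecutive visits to $B$.

> **Lemma 6.** Let $B$ be a layer of $K$. Every $B$-chain is a path that visits $B$ in increasing order. Let $\mu(z)$ be the maximum length of a $B$-chain ending at $z$, and let $\sigma(z)=1+\lfloor\mu(z)/t\rfloor$. Then $(B,\sigma)$ is a ranking of $G[K]$. A longest chain ending at each $z\in B$ can be found in polynomial time.

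*Proof.* The segments between consecutive visits to $B$ are paths, so the visits increase. Suppose that $v\notin B$ lies in two segments. Let $y$ be the start of the later segment and $y'$ the end of the earlier one, so that $y'\le y$. Through $v$ we obtain a walk from $y$ to $y'$ of length in $[1,18t]$. This gives $y<y'$, a contradiction.

A path $Q$ in $G[K]$ of length at most $9t$ from $y\in B$ to $z\in B$ extends every chain ending at $y$. So $\mu(z)\ge\mu(y)+|Q|$, which proves the ranking property. Finally, we can compute a longest walk of length at most $9t$ between each pair of vertices, and then apply dynamic programming along the order of $B$. ∎

We obtain layers in two ways. The first uses a standard property of depth-first search [9, 13].

> **Lemma 7.** Let $P$ be a path entering $K$. Run a depth-first search in $G[K]$ from the last vertex of $P$. Let $X$ be the set of vertices of depth less than $t$, ordered by decreasing finishing time. Then $X$ is $36t$-ordered and forms a layer of $K$ of height $|P|$. Moreover, for every nonempty $Z\subseteq K\setminus X$ we can find a path of length at least $|P|+t$ entering $Z$.

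*Proof.* Suppose that a path $Q$ in $G[K]$ of length at most $36t$ goes from $y\in X$ to a vertex that finishes later than $y$. Let $v$ be the first vertex of $Q$ that finishes later than $y$. It is discovered before its predecessor on $Q$ finishes, so it is on the stack when $y$ finishes. Thus $v$ is a proper ancestor of $y$. The tree path from $v$ to $y$ and $Q[y,v]$ form a closed walk of positive length less than $37t$, which is impossible.

For $A_y$ take $P$ followed by the tree path to $y$. To enter $Z$, take $P$ followed by the tree path to the first discovered vertex of $Z$. ∎

The second way turns a chain into a layer of a smaller set. Part 2 of the next lemma is the source of all our charging.

> **Lemma 8.** Let $B$ be a layer of $K$ of height $\beta$, and let $K'\subseteq K\setminus B$ induce a strongly connected subgraph. Let $S_0$ be a $B$-chain whose last vertex has distance at most $6t$ to $K'$ in $G[K]$. Let $S$ be a subpath of $S_0$ with both ends in $B$ such that $V(S)\cap B$ is $36t$-ordered. Then:
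>
> 1. The set $V(S)\cap K'$, ordered along $S$, forms a layer of $K'$ of height $\beta$.
> 2. For every nonempty $Z\subseteq K'\setminus V(S)$ we can find, in polynomial time, a path entering $Z$ of length at least $\beta+t\big(\sqrt{|S|/t}-9\big)$.

*Proof.* We first prove the following.

$(\ast)$ *Every path in $G[K]$ from a vertex $v$ of $S$ to an earlier vertex $v'$ of $S$ has length more than $18t$.*

Suppose otherwise. Let $y$ be the last vertex of $B$ on $S$ at or before $v$, and let $y'$ be the first one at or after $v'$. There is a walk from $y$ via $v$ and $v'$ to $y'$ of length in $[1,36t]$. Hence $y<y'$, so $y$ precedes $y'$ on $S$. By the choice of $y$ and $y'$, the subpath $S[v',v]$ then avoids $B$, and so it has length at most $9t$. We obtain a closed walk of length in $[1,27t]$, a contradiction.

For part 1, the order is valid by $(\ast)$. Let $s$ be the first vertex of $S$. As the access path of $v\in V(S)\cap K'$, take $A_s$ followed by $S[s,v]$. This is a path, because $S$ stays in $K$ and contains no vertex of $B$ smaller than $s$. It meets $K'$ only in $S[s,v]$, because $B\cap K'=\emptyset$.

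For part 2, let $z$ be the last vertex of $S$. Starting at $z$, follow the rest of $S_0$, then a shortest path in $G[K]$ to $K'$, and then a path in $G[K']$ to $Z$. Every vertex of $B$ on this walk is at least $z$ in the order. From the walk, extract a path $Q$ that starts at $z$ and enters $Z$. Then $A_z$ followed by $Q$ is a path entering $Z$, of length at least
$$\beta+|Q|.\tag{1}$$

When $Q$ is short, we use $S$ instead. Let $q_1$ be the last vertex of $Q$ that lies on $S$. As long as $q_j\ne z$, let $q_{j+1}$ be the last vertex of $Q$ among those that lie on $S$ strictly after $q_j$. This process ends with some $q_r=z$. Each $q_{j+1}$ precedes $q_j$ on $Q$ and follows it on $S$. So $(\ast)$ gives $r\le1+|Q|/(18t)$.

Put $q_0=s$, and choose $j$ such that $S[q_{j-1},q_j]$ has length at least $|S|/r$. Assume for the moment that $|S|/r>9t$. If $j=1$, let $y=s$. Otherwise, let $y$ be the first vertex of $B$ on $S$ strictly after $q_{j-1}$. Concatenate $A_y$, then $S[y,q_j]$, then the part of $Q$ from $q_j$ onwards.

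By the choice of $q_j$, the last two pieces share only $q_j$. They lie in $K$ and contain no vertex of $B$ smaller than $y$, so they meet $A_y$ only in $y$. We have thus built a path entering $Z$, of length at least
$$\beta+|S|/r-9t.\tag{2}$$
If $|S|/r\le9t$, then the path from (1) already has this length.

Let the longest path obtained have length $\beta+\gamma t$. By (1) we have $r\le\gamma+9$. By (2) we have $|S|/t\le r(\gamma+9)\le(\gamma+9)^2$, as required. ∎

After removing layers we pass to strong components, so we must also handle the edges between them. Let $\emptyset\neq U\subseteq K$ and $N=G[K\setminus U]$. A *feeding path* of a strong component $K'$ of $N$ is a path in $N$ that enters $K'$ and whose first vertex has an in-neighbor in $U$. Every component has one, because $G[K]$ is strongly connected.

Suppose that a feeding path $F(K')$ has been chosen for every component. The *offset* of $K'$, and of each of its vertices, is $\delta(K')=\lfloor|F(K')|/t\rfloor$. An *exit* is a vertex of $N$ that has an out-neighbor in a different component with the same offset.

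> **Lemma 9.** The feeding paths can be chosen in polynomial time so that
>
> 1. offsets do not decrease along the edges of $N$, and
> 2. no path in $N$ of length in $[t,9t]$ joins two exits with equal offsets.
>
> Consequently, the exits with $\sigma=1+\delta$ form a ranking of $N$.

*Proof.* Start with arbitrary feeding paths. We show that any violation lets us lengthen one of them, which can happen only polynomially often. Violations can be detected in polynomial time by Observation 4. Note that in $N$, the only vertex of $F(K')$ reachable from $K'$ is the last one.

Suppose that an edge goes from a component $K_1$ to a component $K_2$ with smaller offset. Extend $F(K_1)$ inside $K_1$ and then along this edge. The result is a longer feeding path of $K_2$.

Now suppose that a path $Q$ of length in $[t,9t]$ goes from an exit $y\in K_1$ to an exit $z$, both with offset $\delta$. Let $(y,y^+)$ and $(z,z^+)$ be edges witnessing that they are exits. Let $W$ be a path in $G[K_1]$ from the end of $F(K_1)$ to $y$.

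If $|W|\ge t$, extend $F(K_1)$ by $W$ and $(y,y^+)$. Otherwise extend it by $W$, $Q$ and $(z,z^+)$; this extension has length at most $10t$, so it is a path. In either case we obtain a feeding path of length at least $(\delta+1)t$ for a component with offset $\delta$. ∎

## 4 The Oriented Coloring

We now prove Theorem 3.

**Construction.** We build a rooted tree of vertex sets called *cells*, each inducing a strongly connected subgraph. A cell $K$ comes with

- a path $P_K$ entering $K$;
- a possibly empty path $S_K$, called its *route*, and a number $\beta(K)\le|P_K|$, such that $Y_K=V(S_K)\cap K$, ordered along $S_K$, forms a layer of $K$ of height $\beta(K)$.

An empty path counts as having length 0. We put $n(K)=1+\lfloor|S_K|/t\rfloor$. The root cell is $V(G)$, with a one-vertex path, an empty route and $\beta=0$.

To process a cell $K$, let $X_K$ be the layer that Lemma 7 produces from $P_K$. The children of $K$ are the strong components of
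$$N_K=G[K\setminus(X_K\cup Y_K)].$$
We give them offsets by Lemma 9. For each child $K'$, we let $P_{K'}$ be the longest of the following paths entering $K'$:

- the path given by Lemma 7;
- the feeding path of $K'$, preceded by an access path of an in-neighbor in $X_K\cup Y_K$;
- if $S_K$ is nonempty, the path given by part 2 of Lemma 8, with $Z=K'$, in the application that created $S_K$.

As we specify next, every nonempty route is created by Lemma 8. Hence

$$|P_{K'}|\ \ge\ \max\Big\{|P_K|+t,\ \ \beta(K)+t\,\delta(K'),\ \ \beta(K)+t\big(\sqrt{n(K)-1}-9\big)\Big\}.\tag{3}$$

It remains to choose the route of $K'$. Among the chains whose last vertex has distance at most $6t$ to $K'$ in $G[K]$, let $S^X$ be a longest $X_K$-chain and let $T$ be a longest $Y_K$-chain. Each is empty if no such chain exists.

Split the vertices of $S_K$ into at most $n(K)$ intervals of at most $t$ consecutive vertices. By Observation 4, the vertices of $Y_K$ in any one interval form a $36t$-ordered set. Since $T$ visits $Y_K$ in increasing order, it consists of at most $n(K)$ subchains, each meeting $Y_K$ within a single interval, joined by segments of length at most $9t$. Let $S^Y$ be the longest of these subchains, or the empty path if $T$ is empty. Then
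$$|T|\le n(K)\,(|S^Y|+9t).\tag{4}$$

There are two cases.

- If $|S^Y|\ge\max\{|S^X|,\,2t\,n(K)\}$, we call $K'$ an *heir*, and set $S_{K'}=S^Y$ and $\beta(K')=\beta(K)$.
- Otherwise we set $S_{K'}=S^X$ and $\beta(K')=|P_K|$.

If the route is nonempty, Lemma 8 applies, with $B=Y_K$ in the first case and $B=X_K$ in the second. It makes $Y_{K'}$ a layer of the required height. The sets $X_K$ are nonempty and pairwise disjoint, so there are at most $|V(G)|$ cells, and the construction takes polynomial time.

Finally we define the colors. The cells containing a vertex $w$ form a sequence $K_0\supset K_1\supset\dots\supset K_m$. The color of $w$ is the sequence of integers that lists, for $i=0,\dots,m$ in turn,

- if $i\ge1$, the offset $\delta(K_i)$ and the signature of $w$ for the ranking of the exits of $N_{K_{i-1}}$;
- the signatures of $w$ for the two rankings of $G[K_i]$ that Lemma 6 derives from $X_{K_i}$ and $Y_{K_i}$.

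**Correctness.** We show that two paths violating the definition would have to survive every level of the decomposition.

> **Lemma 10.** The coloring is $t$-oriented.

*Proof.* Suppose that there are medium paths from $w$ to $u$ and from $u'$ to $w'$, where $w,w'$ share a color and $u,u'$ share a color. The two paths may coincide. Let $H_i$ and $N_i$ be the disjoint unions of the graphs $G[K]$ and $N_K$, respectively, over the cells $K$ at depth $i$. Rankings of the parts combine into a ranking of a disjoint union, with the same signatures.

We prove by induction that both paths lie in $H_i$ for every $i$. This is a contradiction, since $H_i$ is eventually empty.

We have $H_0=G$. If both paths lie in $H_i$, then by Lemma 5 they avoid all sets $X_K$ and $Y_K$ at depth $i$. So they lie in $N_i$. The offsets in $N_i$ satisfy
$$\delta(w)\le\delta(u)=\delta(u')\le\delta(w')=\delta(w),$$
so the offset is constant along both paths. If either path used an edge between different strong components of $N_i$, the tail of that edge would be an exit. Lemma 5 rules this out. Hence both paths lie in $H_{i+1}$. ∎

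**Counting the Colors.** Let $P$ be the longest among the paths $P_K$, the chosen feeding paths, the longest chains of all layers, and a shortest cycle of $G$ with one edge removed. Put $\kappa=|P|/t$, so that $\kappa\ge1$.

> **Lemma 11.** The number of colors is $2^{O(\kappa)}$.

*Proof.* An integer $x\ge0$ has a prefix-free encoding with $O(\log(2+x))$ bits. It therefore suffices to show that each color is encoded in this way by $O(\kappa)$ bits.

Fix a vertex $w$ with cells $K_0,\dots,K_m$. Write $n_i=n(K_i)$, $\delta_i=\delta(K_i)$ and $\lambda_i=|P_{K_i}|/t$. By (3) we have $\lambda_{i+1}\ge\lambda_i+1$, so $m\le\kappa$.

Let $i<m$, and consider the choice of the route of $K_{i+1}$. In both cases of that choice,
$$|S^X|\le t\,n_{i+1}\qquad\text{and}\qquad |S^Y|\le t\max\{n_{i+1},2n_i\}.$$
Then (4) gives $|T|\le11t\,n_i^2n_{i+1}$. Since $w\in K_{i+1}$, the entries of its two signatures in $G[K_i]$ are at most $2+11n_i^2n_{i+1}$.

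The entries of its two signatures in $G[K_m]$ are at most $\kappa+2$. The entries of its signature in $N_{K_{i-1}}$ are at most $\delta_i+2$, because offsets do not decrease along edges. Also $\delta_1\le\kappa$ and $n_0=1$. Setting $\delta_{m+1}=0$, we see that the number of bits is

$$O\Big(\kappa+\sum_{i=1}^m\big(\log n_i+\log(1+\delta_{i+1})\big)\Big).\tag{5}$$

The cell $K_1$, if it exists, is not an heir, because the root has an empty route. So we can partition $\{1,\dots,m\}$ into *runs* $\{p,\dots,q\}$, in which $K_p$ is not an heir and $K_{p+1},\dots,K_q$ are heirs. Throughout such a run we have $\beta(K_i)=t\lambda_{p-1}$.

Define the *gain* of the run as $\gamma=\lambda_{q+1}-\lambda_{p-1}$ if $q<m$, and as $\gamma=\kappa$ if $q=m$. In both cases $\gamma\geq 1$, and for every $i$ in the run
$$n_i\le1+(\gamma+9)^2\qquad\text{and}\qquad\delta_{i+1}\le\gamma.$$
For $q<m$ this follows from (3), and for $q=m$ from the definition of $\kappa$.

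By the definition of an heir, $n_i$ at least doubles at each step of the run. The run therefore has $O(\log(\gamma+10))$ elements. Its contribution to the sum in (5) is $O(\log^2(\gamma+10))=O(\gamma)$.

Apart from the last run, the increment $\lambda_{j+1}-\lambda_j$ counts only towards the gains of runs containing $j$ or $j+1$. So the gains sum to at most $3\kappa$, and (5) is $O(\kappa)$. ∎

Lemmas 10 and 11 together prove Theorem 3.

## 5 Finding the Long Path

This is the only section in which out-degrees play a role.

> **Lemma 12.** Suppose that $G$ has minimum out-degree at least $d$, and that a $t$-oriented coloring with $M$ colors is given. In polynomial time we can find a path whose length $m$ satisfies
> $$d\le 3m/t+2\log M+3.$$

*Proof.* We run a depth-first search along reversed edges, starting from any vertex. The stack is a sequence $v_0,\dots,v_i$ such that $v_i\to v_{i-1}\to\dots\to v_0$ is a path. The *candidates* are the undiscovered in-neighbors of $v_i$. If there are none, we pop $v_i$. Otherwise we push a candidate as $v_{i+1}$, and we call this *step $i$*.

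A step may give each color a *plus* or a *minus*. These marks are erased when the vertex pushed in that step is popped. A color $\alpha$ that currently has $p$ pluses and $q$ minuses has weight
$$\omega(\alpha)=(3/2)^p(1/2)^q.$$
We keep the total weight at most $M$, its initial value. A pop restores an earlier state, so only pushes need attention. We choose $v_{i+1}$ by the following rules.

*Rule 1.* If some candidate $x$ satisfies $\mathrm{dist}_G(y,x)>t$ for every other candidate $y$, push $x$ and give no marks.

*Rule 2.* Otherwise, every candidate can be reached from another candidate by a path of length in $[1,t]$. By concatenating such paths backwards, we find for every candidate $x$ a candidate $r(x)$ and a path from $r(x)$ to $x$ of length in $[t,2t]$.

Let $C$ be the set of colors of the candidates, and let $W$ be their total weight. Since the coloring is $t$-oriented,
$$\sum_{\alpha'\in C}\omega(\alpha')\sum_{\alpha\in C:\ \alpha\Rightarrow\alpha'}\omega(\alpha)\ \le\ W^2/2 .$$
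So we can choose $\alpha'\in C$ for which the inner sum is at most $W/2$. Take a candidate $x$ of color $\alpha'$ and push $r(x)$. Give a plus to every $\alpha\in C$ with $\alpha\Rightarrow\alpha'$, and a minus to every other color in $C$. The total weight does not increase.

Under Rule 2, every vertex $y$ with $\mathrm{dist}_G(y,r(x))\le t$ has a medium path to $x$, whether or not $y$ is a candidate. This gives the following property.

$(\ast\ast)$ *If $\alpha$ gets a minus in step $i$, then no vertex of color $\alpha$ has distance at most $t$ to $v_{i+1}$.*

Since $G$ is strongly connected, the search discovers every vertex. Let $v_0,\dots,v_m$ be the stack just after the last vertex $w=v_m$ is pushed. From now on we consider only the steps $0,\dots,m-1$ that created this stack. Let $w$ have color $\alpha$, with $p$ pluses and $q$ minuses.

If $i<i'\le i+t$, then every candidate in step $i'$ has distance at most $i'-i\le t$ to $v_{i+1}$. By $(\ast\ast)$, the minuses of $\alpha$ are therefore more than $t$ steps apart, and $q\le m/t+1$. From $\omega(\alpha)\le M$ we get
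$$p\le2(\log M+q)\le2\log M+2m/t+2.$$

No out-neighbor of $w$ can be popped while $w$ is undiscovered. So $w$ has out-neighbors $v_{i_1},\dots,v_{i_d}$ with $i_1<\dots<i_d<m$, and $w$ is a candidate in each step $i_j$.

Suppose that $i_{j+1}-i_j\le t$. Then $w\ne v_{i_j+1}$ and $\mathrm{dist}_G(w,v_{i_j+1})\le t$. Hence step $i_j$ used Rule 2, and by $(\ast\ast)$ it gave $\alpha$ a plus. At most $m/t$ of the differences $i_{j+1}-i_j$ exceed $t$. Therefore $d-1\le p+m/t$, and the stack is the required path. ∎

It remains to combine the two paths that we have found.

> **Theorem 1.** There is a constant $c>0$ such that every digraph with minimum out-degree $d\ge1$ and girth $g$ contains a path of length at least $c\cdot gd$. Such a path can be found in deterministic polynomial time.

*Proof.* If $g<50$, extend a path greedily for as long as possible. All out-neighbors of its last vertex lie on it, so its length is at least $d\ge gd/50$.

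Otherwise let $t=\lfloor g/50\rfloor\ge g/100$. Let $G$ be a strong component with no outgoing edges. It has minimum out-degree at least $d$ and girth at least $50t$. Theorem 3 gives a path $P$ with $|P|\ge t$ and a $t$-oriented coloring with $M$ colors, where $\log M=O(|P|/t)$. Lemma 12 then gives a path of length $m$ with
$$d\le3m/t+2\log M+3=O\big(\max\{m,|P|\}/t\big).$$
The longer of the two paths has length $\Omega(td)=\Omega(gd)$. ∎
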